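\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Vf}{V_{\mathrm f}}
\newcommand{\Vc}{V_{\mathrm c}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\norm}[1]{\|#1\|}

\title[Planar determinants by numerical upscaling]{Computation of planar determinants by numerical upscaling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a randomized algorithm that computes the determinant of a grounded planar Laplacian of order $n$ and condition number $\kappa$ to relative accuracy $\varepsilon$ in $O(n\log^C(n\kappa/\varepsilon))$ arithmetic operations. The diagonal of the inverse and its entries along the edges are obtained at the same cost. In particular, the number of spanning trees of a planar graph and the effective resistances of all its edges can be computed to inverse polynomial accuracy in nearly linear time. This improves on the cost $O(n^{\omega/2})$ of nested dissection. The method applies an energy-orthogonal two-scale decomposition recursively. Its analysis rests on an inequality for totally nonnegative matrices, which shows that the coarse matrices are compressible whatever the weights are.
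\end{abstract}

\maketitle

\section{Introduction}
This paper is about computing the product of all eigenvalues of a discrete diffusion operator on a planar graph with arbitrary weights. Let $A\in\R^{n\times n}$, $n\geq2$, be symmetric, with nonpositive off-diagonal entries and nonnegative row sums. After scaling, assume that its spectrum satisfies
\begin{equation}\label{e:spec}
\sigma(A)\subset[\kappa^{-1},1]
\end{equation}
for a given number $\kappa$. Assume also that the graph with an edge $\{y,z\}$ for each nonzero off-diagonal entry $A_{yz}$ is planar. We call $A$ a \emph{planar network matrix}. Given $0<\varepsilon\leq1/2$, we want to approximate
\begin{equation}\label{e:goal}
\det A\qquad\text{and}\qquad \Gamma_{yz}:=(A^{-1})_{yz}\quad\text{for all }y,z\text{ with }A_{yz}\neq0,
\end{equation}
the former to relative and the latter to absolute accuracy $\varepsilon$. For a grounded graph Laplacian, these quantities give the number of spanning trees and the effective resistances of the edges. For a Gaussian Markov field, they give the partition function and the marginal variances.

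The classical method for \eqref{e:goal} is nested dissection \cite{Geo73,LRT79}, together with the recurrences of \cite{ET75} for the inverse. It takes $O(n^{3/2})$ operations, or $O(n^{\omega/2})$ if matrices of order $k$ are multiplied in $O(k^\omega)$ operations; see also \cite{AY13}. A linear system with matrix $A$ can be solved in nearly linear time \cite{ST14}, but this does not yield \eqref{e:goal}. The algorithms built on such solvers, for determinants \cite{DPPR17,CGP18,LPY25} and for resistances \cite{SS11,CGP18}, have a cost that is polynomial in $1/\varepsilon$. The same holds for the sparsified nested dissection of \cite{DGG22}. For general graphs, fast algorithms of high accuracy would improve triangle detection \cite{MNS18}. For planar graphs it has, to our knowledge, remained open whether high accuracy is possible in nearly linear time, even for unweighted subgraphs of the square grid.

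We show that it is. Theorem~\ref{t:main} computes \eqref{e:goal} with high probability in
\begin{equation}\label{e:cost}
O\bigl(n\log^C(n\kappa/\varepsilon)\bigr)
\end{equation}
arithmetic operations, where $C$ is an absolute constant. There is no assumption on degrees, on geometry, or on the arrangement of the weights, and fast matrix multiplication is not used.

Our method resembles the upscaling of eigenvalue problems by M\r{a}lqvist and Peterseim \cite{MP15}. They take the kernel of an interpolation operator as the fine scale space and its energy-orthogonal complement as the coarse space. Each coarse basis function comes from a separate corrector problem, and the dense coarse matrix is replaced by a sparse one at an exponentially small loss. Our algorithm has a similar structure on every level of a hierarchy of subgraphs. Our interpolation operator is the restriction to the boundary of a subgraph, so the decomposition is algebraically that of nested dissection. However, as in \cite{MP15}, the fine scale block is never factorized. On a subgraph with $k$ coarse vertices we solve $O(k)$ independent corrector problems, each in nearly $O(k)$ operations.

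This requires compressed coarse matrices. In \cite{MP15}, compression follows from the exponential decay of the correctors \cite{MP14}, whose rate deteriorates with the contrast of the coefficient. Rank-structured solvers \cite{XCGL09} and the sparse Cholesky factorization of \cite{SSO21} likewise rely on estimates for elliptic equations; see \cite{BH03,Ma23,HMP26}, and \cite{Beb16} for high contrast. For such equations, \cite{SSO21} already gives determinants at nearly linear cost. General networks behave differently. If $k$ long parallel wires join two distant parts of the boundary, then these parts interact with full rank.

The new ingredient is that two such interactions cannot cross. We prove that a totally nonnegative matrix $M$ with four $r\times r$ blocks satisfies
\begin{equation}\label{e:cross}
M=\begin{pmatrix}*&B\\ C&*\end{pmatrix}\quad\Longrightarrow\quad\det B\,\det C\leq2^{-r^2}\per M,
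\end{equation}
where $\per$ is the permanent. It follows that one of any two crossing interactions in a planar network has logarithmic numerical rank. Total nonnegativity of planar networks is due to \cite{CIM98,Fom01}. The proof of \eqref{e:cross} uses the colouring of path systems behind the Temperley--Lieb immanants of \cite{RS05}. The role of \eqref{e:cross} is analogous to that of the Monge property in planar shortest path algorithms \cite{FR06}.

Section~\ref{s:pre} constructs the hierarchy and states the results that we quote. Section~\ref{s:two} introduces the two-scale decompositions, and Section~\ref{s:quasi} proves \eqref{e:cross} and the resulting quasi-orthogonality of the coarse basis. The algorithm is described in Section~\ref{s:alg} and analysed in Section~\ref{s:err}. Section~\ref{s:prac} discusses applications and limitations.

Throughout, $x\lesssim y$ means $x\leq C\log^C(n\kappa/\varepsilon)\,y$ with an absolute constant $C$. We write $M[X,Y]$ for a submatrix, $\sigma_1\geq\sigma_2\geq\dots$ for singular values (continued by zeros), and $\norm{\cdot}$ for the Euclidean and spectral norms. Inequalities between symmetric matrices are meant in the sense of quadratic forms. Finally, $N:=10n\kappa$.

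\section{Planar Networks and Coarse Vertices}\label{s:pre}
This section fixes the hierarchy on which the method operates and collects three known results.

\subsection{Pieces and terminals}
Let $(\N,\E)$ be the graph of $A$, so that $|\E|\leq3n$. Isolated vertices are $1\times1$ blocks of $A$, and we assume that there are none. Put $w_{yz}:=-A_{yz}$ for $y\neq z$, and let $d_y\geq0$ be the sum of row $y$. A \emph{piece} is a set $P\subset\E$. Its vertex set is $\N(P)$ and its energy is
\[
a_P(u,v):=\sum_{\{y,z\}\in P}\Bigl(w_{yz}(u_y-u_z)(v_y-v_z)+\frac{d_yu_yv_y}{\deg y}+\frac{d_zu_zv_z}{\deg z}\Bigr),
\]
where degrees are taken in $\E$. Let $A_P$ be the matrix of $a_P$ on $\R^{\N(P)}$. Then $A_\E=A$ and $0\leq A_P\leq I$.

A vertex of $P$ is a \emph{terminal} if it meets an edge outside $P$, and \emph{inner} otherwise. The terminals form the set $T_P$ of coarse vertices, and the inner vertices form the set $J_P$. The rows of $A_P$ and $A$ at an inner vertex agree.

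Suppose that $T_P$ is partitioned into nonempty \emph{groups}. For each group add a new vertex, its \emph{apex}, adjacent to all members of the group. The partition is called \emph{planar} if the resulting graph $P^*$ is planar. An embedding of $P^*$ orders each group cyclically around its apex. We cut this order at some place to make it linear, and call its intervals \emph{arcs}.

\subsection{Hierarchy of pieces}
The next lemma is a simple variant of the decompositions in \cite{FR06,KMS13}. It uses Miller's theorem \cite{Mil86}: if the faces of a plane triangulation with $p$ vertices carry nonnegative weights, none exceeding $2/3$ of the total, then one can find in linear time a simple cycle of length at most $\sqrt{8p}$ with at most $2/3$ of the weight on either side.

\begin{lemma}[Hierarchy of pieces]\label{l:tree}
In $O(n\log n)$ operations one can compute a binary tree of pieces with root $\E$ and depth $D=O(\log n)$ with the following properties. The leaves have at most four edges, and every other piece is the disjoint union of its two children, one of which may be empty. Each piece comes with a planar partition of its terminals into at most $D$ groups. Moreover,
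\begin{equation}\label{e:sumsq}
\sum_P|T_P|^2=O(n\log n).
\end{equation}
\end{lemma}
\begin{proof}
The root has no terminals. Let $P$ be a piece with $|P|\geq5$ and with a planar partition. Embed $P^*$, which has at most $4|P|$ vertices, and complete it to a triangulation. Assign each edge of $P$ and each terminal to an incident triangle. If $P$ has odd depth and $b:=|T_P|\geq5$, weight each triangle by its number of assigned terminals. Otherwise weight it by its number of assigned edges. The weights are at most $3$, so Miller's theorem gives a cycle of length $s$ with $s^2\leq32|P|$. Let $P_1$ and $P_2$ consist of the edges assigned to the two sides.

A terminal of $P_i$ either lies on the cycle or is a terminal of $P$ strictly on side $i$. Terminals of the second kind keep their apices. Those of the first kind form a new group, whose apex is drawn on the other side of the cycle. This is a planar partition with at most one additional group. Any two consecutive levels reduce the number of edges by the factor $2/3$. Hence $D=O(\log n)$, and each level costs $O(n)$.

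Let $b_i$ be the number of terminals of $P$ strictly on side $i$. Then $b_1+b_2\leq b$ and
\[
|T_{P_1}|^2+|T_{P_2}|^2\leq\tfrac{11}{10}(b_1^2+b_2^2)+22s^2.
\]
Always $b_1^2+b_2^2\leq b^2$, and at odd depth $b_1^2+b_2^2\leq\frac23b^2+16$. Thus the sum $Q_\ell$ of $|T_P|^2$ over the pieces of depth $\ell$ satisfies $Q_{\ell+2}\leq(\frac{11}{10})^2\frac23Q_\ell+O(n)$. The factor is less than one, so $Q_\ell=O(n)$.
\end{proof}

\subsection{Total nonnegativity and linear solvers}
A matrix is \emph{totally nonnegative} if all its minors are nonnegative. We use the following results.

\begin{enumerate}
\item[(LW)] \emph{Loewner and Whitney}; see \cite{FJ11}. A nonsingular totally nonnegative matrix is a product of positive diagonal matrices and matrices $I+te_ie_{i\pm1}^{\top}$ with $t\geq0$. Every square totally nonnegative matrix is a limit of nonsingular ones.
\item[(F)] \emph{Fomin} \cite[Section~6]{Fom01}. In a finite directed graph with nonnegative edge weights, let $W(x,y)$ be the sum of the weights of all walks from $x$ to $y$, and assume that these sums converge. Let $x_1,\dots,x_p,y_1,\dots,y_q$ be distinct vertices. Suppose that for $i<i'$ and $j<j'$, every walk from $x_i$ to $y_{j'}$ shares a vertex with every walk from $x_{i'}$ to $y_j$. Then $(W(x_i,y_j))_{i,j}$ is totally nonnegative.
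\item[(ST)] \emph{Spielman and Teng} \cite{ST11,ST14}; see also \cite{KS16}. Let $B$ be a symmetric matrix of order $k\leq n$ with nonpositive off-diagonal entries, nonnegative row sums, $m$ nonzero entries, and condition number $O(\kappa)$. With probability at least $1-n^{-20}$, in $\lesssim m$ operations, one can compute
\begin{enumerate}
\item[(i)] a matrix $B'$ with the same sign conditions, with $\lesssim k$ nonzero entries, and with $\frac12B\leq B'\leq2B$;
\item[(ii)] a symmetric linear operator $Z$ with $\frac12B^{-1}\leq Z\leq2B^{-1}$ that can be applied to a vector in $\lesssim m$ operations.
\end{enumerate}
\end{enumerate}

\section{Two-scale Decompositions}\label{s:two}
We first decompose the functions on one piece and then relate the decompositions on consecutive levels. The algebra in this section is classical.

\subsection{Energy-orthogonal decomposition}
Fix a piece $P$, and write $T=T_P$, $J=J_P$ and $V=\R^{\N(P)}$. The fine scale space is the kernel of the restriction to the coarse vertices,
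\[
\Vf:=\{v\in V\;\vert\;v|_T=0\}.
\]
The form $a_P$ is positive definite on $\Vf$, where its matrix is $A[J,J]$. For $z\in T$, let $\psi_z\in\Vf$ solve the corrector problem
\begin{equation}\label{e:corr}
a_P(\psi_z,v)=a_P(e_z,v)\quad\text{for all }v\in\Vf.
\end{equation}
The functions $\varphi_z:=e_z-\psi_z$ span the coarse space $\Vc$. The \emph{coarse matrix} is $S_P:=(a_P(\varphi_y,\varphi_z))_{y,z\in T}$.

\begin{lemma}[Energy-orthogonal two-scale decomposition]\label{l:two}
We have $V=\Vc\oplus\Vf$ and $a_P(\Vc,\Vf)=0$. The matrix $S_P$ is the Schur complement of $A_P$ onto $T$, and $0\leq S_P\leq I$. For $y\neq z$,
\begin{equation}\label{e:walk}
-S_P(y,z)=\sum\frac{w_{yx_1}w_{x_1x_2}\cdots w_{x_lz}}{A_{x_1x_1}\cdots A_{x_lx_l}},
\end{equation}
where the sum is over all walks $y,x_1,\dots,x_l,z$ in $P$ with $l\geq0$ and $x_i\in J$. Moreover,
\begin{equation}\label{e:rows}
\sum_{z\neq y}|S_P(y,z)|\leq S_P(y,y)\leq1.
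\end{equation}
\end{lemma}
\begin{proof}
The decomposition and the formula
\[
S_P=A_P[T,T]-A_P[T,J]\,A[J,J]^{-1}A_P[J,T]
\]
follow from \eqref{e:corr}. They give $0\leq S_P\leq A_P[T,T]\leq I$. Write $A[J,J]=\Delta-W$ with $\Delta$ diagonal and $W$ off-diagonal. The matrix $\Delta^{-1/2}W\Delta^{-1/2}$ has nonnegative entries and its largest eigenvalue is less than one. By the Perron--Frobenius theorem, so is its spectral radius. The Neumann series then gives \eqref{e:walk} and shows that $A[J,J]^{-1}$ has nonnegative entries. Since $A_P\mathbf1$ has nonnegative entries, so does
\[
S_P\mathbf1=(A_P\mathbf1)_T-A_P[T,J]\,A[J,J]^{-1}(A_P\mathbf1)_J.
\]
This proves \eqref{e:rows}.
\end{proof}

\subsection{Nested decompositions}
If $P$ has children $P_1$ and $P_2$, put
\[
U:=T_{P_1}\cup T_{P_2},\qquad K:=S_{P_1}+S_{P_2},
\]
where both summands are extended by zero to $U\times U$. For a leaf, put $U:=\N(P)$ and $K:=A_P$. In both cases $T\subset U$. Set $F:=U\setminus T$, and define $\Phi:\R^T\to\R^U$ by
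\[
(\Phi u)|_T=u,\qquad(\Phi u)|_F=-K[F,F]^{-1}K[F,T]u.
\]
The columns of $\Phi$ are the coarse basis functions $\varphi_z$ restricted to $U$. We add the index $P$ to these objects when needed.

\begin{lemma}[Nested decompositions]\label{l:nest}
We have $0\leq K\leq I$, $\sigma(K[F,F])\subset[\kappa^{-1},1]$ and $\norm{\Phi}\leq2\kappa$. The sets $F_P$ partition $\N$, and
\begin{align}
S_P&=K[T,U]\,\Phi,\label{e:up}\\
\det A&=\prod_P\det K_P[F_P,F_P],\label{e:det}\\
\Gamma[U,U]&=\Phi\,\Gamma[T,T]\,\Phi^\top+K[F,F]^{-1},\label{e:down}
\end{align}
where the last summand is extended by zero.
\end{lemma}
\begin{proof}
Let $P$ have children. Then $J_P$ is the disjoint union of $J_{P_1}$, $J_{P_2}$ and $F$, and no edge joins the first two sets. Hence $K$ is the Schur complement of $A_P$ onto $U$, and $K[F,F]$ is that of $A[J_P,J_P]$ onto $F$. For a leaf, both statements are trivial. They imply the spectral bounds, the bound for $\Phi$, and \eqref{e:up}. They also give
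\[
\det A[J_P,J_P]=\det A[J_{P_1},J_{P_1}]\,\det A[J_{P_2},J_{P_2}]\,\det K[F,F],
\]
and \eqref{e:det} follows because $J_\E=\N$.

Finally, eliminate $J_P\setminus F$ from $A$. The inverse of the resulting matrix is a principal submatrix of $\Gamma$. Its rows indexed by $F$ are those of $K$, extended by zero, because the vertices in $F$ meet only edges of $P$. Therefore $K[F,U]\,\Gamma[U,U]=I[F,U]$. Solving first for $\Gamma[F,T]$ and then for $\Gamma[F,F]$ yields \eqref{e:down}.
\end{proof}

\section{Quasi-orthogonality of the Coarse Basis}\label{s:quasi}
This section shows that, for most pairs of arcs, the associated coarse basis functions are nearly orthogonal in energy up to a space of small dimension.

\subsection{Crossing inequality}
\begin{theorem}[Crossing inequality]\label{t:cross}
Let $M$ be a totally nonnegative matrix of order $2r$. Let $B$ and $C$ be its upper right and lower left $r\times r$ blocks. Then
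\[
\det B\,\det C\leq2^{-r^2}\per M.
\]
\end{theorem}
\begin{proof}
By (LW) and continuity, we may assume that $M=E_1\cdots E_p$ with factors as in (LW). A \emph{path} is a sequence of levels $x_0,\dots,x_p\in\{1,\dots,2r\}$ with nonzero weight $\prod_lE_l(x_{l-1},x_l)$. The weight of a family of paths is the product of their weights. Each factor permits at most one kind of move between levels, and these levels are adjacent. So two paths cannot change order without occupying the same level at some time.

A \emph{system} is a family of $2r$ paths with distinct starting levels and distinct final levels. The total weight of all systems is $\per M$. Colour the paths starting at $1,\dots,r$ red and the others blue. Call a system \emph{proper} if paths of equal colour never meet and the red paths end at $r+1,\dots,2r$. By the Cauchy--Binet formula, the total weight of the proper systems is $\det B\det C$.

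Fix the multiset $H$ of steps $(l,x_{l-1},x_l)$ used by some proper system. All systems with step multiset $H$ have the same weight. It therefore suffices to show that at most the fraction $2^{-r^2}$ of them is proper.

Sorting the occupied levels at each time gives $2r$ paths with step multiset $H$, which we call \emph{wires}. At most two wires occupy the same level at any time. A \emph{meeting} is a maximal time interval during which two consecutive wires coincide. Let there be $\nu$ meetings, and list them by starting time. A system with step multiset $H$ is obtained by deciding, at each meeting, whether the two paths exchange their wires. Different decisions give different systems, so there are exactly $2^\nu$ of them.

The meetings cut the wires into \emph{segments}. Proper systems correspond to the red--blue colourings of the segments with the following properties:
\begin{enumerate}
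\item[(a)] at each meeting, the two incoming segments have different colours, and so do the two outgoing segments;
\item[(b)] the initial segments are $r$ red followed by $r$ blue, and the final segments are $r$ blue followed by $r$ red.
\end{enumerate}
This definition makes sense for any list of $\nu$ meetings of consecutive wires. We prove by induction on $\nu$ that the number $Z$ of colourings is at most $2^{\nu-r^2}$.

Suppose that $Z\geq1$. Each meeting transposes at most one pair of adjacent colours, and (b) requires $r^2$ such transpositions. Hence $\nu\geq r^2$, which settles the case $Z=1$.

Let $Z\geq2$. Link the two incoming segments of each meeting, and also the two outgoing ones. Every segment has at most one link at each end, so the links form chains and cycles. By (a), colours alternate along them. A chain ends at an initial or final segment, and its colours are fixed by (b). Since $Z\geq2$, there is a cycle. Consider the first meeting that contributes a link to this cycle. The cycle contains its outgoing segments. It does not contain its incoming segments, since these begin at earlier meetings or at time zero.

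Reversing the colours on the cycle is an involution on the colourings. It switches whether the colours are transposed at this meeting. So exactly $Z/2$ colourings have no transposition there. They are distinct colourings for the list with this meeting deleted. By induction, $Z/2\leq2^{\nu-1-r^2}$.
\end{proof}

Fix $r\geq1$. For a matrix $X$ with finitely many rows and at most countably many columns, put
\[
\mu(X):=\max_{|R|=r}\ \sum_{|Y|=r}|\det X[R,Y]|,
\]
with $\mu(X)=0$ if there are no such minors. Call $X$ \emph{thin} if $\mu(X)\leq2^{-r^2/2}$. Submatrices of thin matrices are thin. For a finite matrix with at most $k$ rows, $\sigma_1\cdots\sigma_r$ is the norm of the matrix of $r\times r$ minors and hence at most $k^r\mu(X)$. Therefore
\begin{equation}\label{e:thin}
X\text{ thin}\quad\Longrightarrow\quad\sigma_r(X)\leq k\,2^{-r/2}.
\end{equation}

\begin{lemma}[Dichotomy]\label{l:dich}
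Let $M=\bigl(\begin{smallmatrix}*&B\\ C&*\end{smallmatrix}\bigr)$ be a totally nonnegative matrix with finitely many rows, with columns indexed by a subset of $\Z$, and with row sums at most one. The blocks may have any size. Then $B$ or $C$ is thin.
\end{lemma}
\begin{proof}
Fix $r$ rows $R$ of $B$ and $r$ rows $R'$ of $C$. Sum Theorem~\ref{t:cross} over all sets $Y$ and $Y'$ of $r$ columns of $B$ and $C$, respectively. Every term of the permanents $\per M[R\cup R',Y'\cup Y]$ occurs in the expanded product of the $2r$ row sums, and no term occurs twice. Hence $\mu(B)\mu(C)\leq2^{-r^2}$.
\end{proof}

\subsection{Interactions between arcs}
\begin{theorem}[Quasi-orthogonality of the coarse basis]\label{t:quasi}
Let $P$ have $k$ terminals and a planar partition into $g$ groups. Split the groups into $m$ arcs in total, and let $r\geq1$. Then all but at most $5gm$ ordered pairs $(X,Y)$ of these arcs satisfy
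\begin{equation}\label{e:quasi}
\sigma_{4r}\bigl(S_P[X,Y]\bigr)\leq4k\,2^{-r/2}.
\end{equation}
\end{theorem}
\begin{proof}
For disjoint sets of terminals $X$ and $Y$, formula \eqref{e:walk} represents $-S_P[X,Y]$ as a matrix of walk sums. The directed graph consists of $X$, $Y$ and the inner vertices, with no edges entering $X$ or leaving $Y$. An edge from $x$ to $x'$ has weight $w_{xx'}/A_{x'x'}$ if $x'$ is inner, and $w_{xx'}$ otherwise. By \eqref{e:rows}, the row sums are at most one. Let $m_\alpha$ be the number of arcs in group $\alpha$.

\emph{Arcs in the same group.} Let $X<X'<Y<Y'$ be four arcs of group $\alpha$. Two walks whose endpoints interleave around the apex share a vertex, because $P^*$ is planar. By (F), the matrix $-S_P[X\cup X',Y\cup Y']$ is totally nonnegative once the order of its columns is reversed. Its upper right and lower left blocks then belong to $(X,Y)$ and $(X',Y')$. By Lemma~\ref{l:dich}, one of them is thin.

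The pairs $X<Y$ whose blocks are not thin thus form noncrossing chords on $m_\alpha$ points of a circle. There are at most $2m_\alpha$ of them. Adding their transposes and the pairs $X=Y$ gives at most $5m_\alpha$ exceptions. All other pairs satisfy \eqref{e:quasi} by \eqref{e:thin}.

\emph{Arcs in different groups $\alpha$ and $\beta$.} Draw $P^*$ on the sphere and remove small discs around the two apices. This leaves an annulus, and we lift the drawing to its universal cover, a strip. (Compare the treatment of cylindric networks in \cite{LP12}.) The lifted apex edges join the lifts of group $\alpha$ to one side of the strip and those of group $\beta$ to the other. Label these lifts $(x,t)$ and $(y,t)$, $t\in\Z$, so that the deck transformation increases $t$ by one and each side is ordered first by $t$. For fixed $t$, we can arrange the order to be that of the group or its reverse. Arcs are intervals in either case.

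Let $W$ be the matrix of lifted walk sums from the lifts of $\alpha$ to those of $\beta$. Two walks across the strip whose endpoints are in opposite orders share a vertex. Applying (F) to finite subgraphs and passing to the limit shows that $W$ is totally nonnegative. Let $W_t$ be its block with rows $(x,0)$ and columns $(y,t)$. Walks lift uniquely, so
\[
-S_P[\alpha,\beta]=\sum_{t\in\Z}W_t.
\]
In particular, the row sums of $W$ are at most one. Form the long matrices
\[
W_{>t}:=(W_{t+1},W_{t+2},\dots),\qquad W_{<t}:=(\dots,W_{t-2},W_{t-1}).
\]
Take the rows $(x,0)$ and $(x,1)$ of $W$, and split the columns after the period $t$. By periodicity, the upper right block is $W_{>t}$ and the lower left block is $W_{<t}$. So for each $t$, one of them is thin.

The number $\mu$ is at most the $r$th power of the largest row sum. Hence $W_{>t}$ is thin for large $t$, and $W_{<t}$ is thin for very negative $t$. It follows that there is a $t$ for which both $W_{<t}$ and $W_{>t+1}$ are thin. Indeed, take the largest $t$ for which $W_{>t}$ is not thin, or a very negative $t$ if there is none. Write
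\begin{equation}\label{e:four}
-S_P[\alpha,\beta]=\sum_{s<t}W_s+W_t+W_{t+1}+\sum_{s>t+1}W_s.
\end{equation}
The two sums are thin. To see this, expand their minors multilinearly in the columns. This produces minors of the long matrices, up to sign, and each of those occurs at most once.

The matrices $W_t$ and $W_{t+1}$ are totally nonnegative. Partition each of them into $m_\alpha\times m_\beta$ blocks according to the arcs. By Lemma~\ref{l:dich}, each antidiagonal of blocks contains at most one block that is not thin. Apart from at most $2(m_\alpha+m_\beta)$ pairs, the restrictions of all four terms in \eqref{e:four} to $X\times Y$ are therefore thin. For these pairs, \eqref{e:thin} and Weyl's inequality for singular values give \eqref{e:quasi}.

The total number of exceptions is at most $5m+4(g-1)m\leq5gm$.
\end{proof}

\begin{remark}[Comparison with exponential decay]
Estimate \eqref{e:quasi} says that there are fewer than $4r$ linear functionals on $\R^Y$ whose common kernel has the following property. For $v$ in the kernel and any $u\in\R^X$,
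\[
\Bigl|a_P\Bigl(\sum_{x\in X}u_x\varphi_x,\sum_{y\in Y}v_y\varphi_y\Bigr)\Bigr|\leq4k\,2^{-r/2}\norm{u}\norm{v}.
\]
This takes the place of the decay estimate used in \cite{MP15}. The rate does not depend on the weights. The exceptional pairs do depend on them, and the algorithm has to find these pairs.
\end{remark}

\section{Upscaled Approximation of the Determinant and the Inverse}\label{s:alg}
The method has two building blocks, the compression of a coarse matrix and the solution of corrector problems. In this section, $\delta$ is a tolerance with $0<\delta\leq N^{-3}$ and $\log(1/\delta)\lesssim1$.

\subsection{Compression of the coarse matrices}
We use adaptive cross approximation, that is, Gaussian elimination with complete pivoting, on a block partition that is refined where necessary.

\begin{lemma}[Compression]\label{l:comp}
Let $P$ be a piece of the hierarchy with $k\geq1$ terminals. Suppose that a matrix $\tilde S$ is given whose entries differ from those of $S_P$ by at most $\delta$. In $\lesssim k^2$ operations one can compute a symmetric operator $\hat S$ with $\norm{\hat S-S_P}\leq5k^2\delta$ that can be applied to a vector in $\lesssim k$ operations.
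\end{lemma}
\begin{proof}
Put $r:=\lceil2\log_2(4/\delta)\rceil$, $\rho:=4r^2$ and $\eta:=4k\delta$. On level $j$, cut each group into consecutive arcs of length $2^j$, the last one possibly shorter. Start on level $\lceil\log_2k\rceil$ with all $g^2$ pairs of groups.

For a pair $(X,Y)$, run elimination with complete pivoting on $\tilde S[X,Y]$. Stop as soon as all remaining entries have modulus at most $\eta$. If this happens after fewer than $\rho$ steps, store the rank-one terms that were subtracted. Their sum approximates each entry of the block within $\eta$. Otherwise the pair \emph{fails}, and we replace it by its at most four subpairs on the next level. No pair fails on level zero.

A pair that satisfies \eqref{e:quasi} does not fail. Indeed, its block of $\tilde S$ has $\sigma_1\leq2$ and $\sigma_{4r}\leq2k\delta=\eta/2$. Every $\rho\times\rho$ minor of this block is therefore bounded in modulus by
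\[
2^{4r}(\eta/2)^{\rho-4r}=\eta^\rho(4/\eta)^{4r}2^{-\rho}\leq\eta^\rho,
\]
since $4/\eta\leq2^r$. In a failing pair, the product of the first $\rho$ pivots is such a minor up to sign, and its modulus exceeds $\eta^\rho$.

By Theorem~\ref{t:quasi}, at most $5g(k2^{-j}+g)$ pairs fail on level $j$. A stored block on level $j$ takes at most $2\rho2^j$ numbers. Since $2^j\leq2k$, each level contributes $O(g^2\rho k)\lesssim k$ numbers, and applying the stored blocks to a vector has the same cost. The blocks examined on one level are disjoint, so the eliminations cost $O(\rho k^2)$ per level. The stored matrix differs from $S_P$ by at most $\eta+\delta\leq5k\delta$ in each entry. Let $\hat S$ be its symmetric part.
\end{proof}

\subsection{Corrector problems}
Let $P$ have children, and put $k:=|U|$. Enumerate $F$, and let $F_i$ consist of its first $i$ elements.

\begin{lemma}[Corrector problems]\label{l:solve}
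Suppose that symmetric approximations of $S_{P_1}$ and $S_{P_2}$ with entrywise error at most $\delta$ are given. After a setup of $\lesssim k^2$ operations, which succeeds with probability at least $1-n^{-18}$, each of the following tasks takes $\lesssim k$ operations:
\begin{enumerate}
\item[(a)] apply a fixed symmetric matrix $\hat K$ with $\norm{\hat K-K}\leq10n^2\delta$ to a vector;
\item[(b)] given $i$ and $b$, compute $K[F_i,F_i]^{-1}b$ with error at most $N^2\delta\norm{b}$;
\item[(c)] given $u$, compute $\Phi u$ with error at most $3N^2\delta\norm{u}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\hat K$ be the sum of the two operators from Lemma~\ref{l:comp}. This gives (a).

To build a preconditioner, add the two given dense matrices and restrict the sum to $F\times F$. Replace its positive off-diagonal entries by zero and add $2n\delta$ to its diagonal. By \eqref{e:rows}, the resulting matrix $B$ has nonnegative row sums, and $\norm{B-K[F,F]}\leq4n\delta$. Since $K[F,F]\geq\kappa^{-1}I$ and $\delta\leq N^{-3}$, we have $\frac12\hat K[F,F]\leq B\leq2\hat K[F,F]$.

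Apply (ST)(i) to $B$, at cost $\lesssim k^2$. Each principal submatrix $B'[F_i,F_i]$ of the result satisfies the assumptions of (ST) and has $\lesssim k$ nonzero entries. Apply (ST)(ii) to each of them, at total cost $\lesssim k^2$. With $\hat K_i:=\hat K[F_i,F_i]$, the resulting operators satisfy
\[
\tfrac18\hat K_i^{-1}\leq Z_i\leq8\hat K_i^{-1}.
\]
The iteration $x\leftarrow x+\frac18Z_i(b-\hat K_ix)$, started at zero, thus reduces the error in the $\hat K_i$-norm by the factor $63/64$ in each step. A step costs $\lesssim k$, and $O(\log(\kappa/\delta))$ steps give $\norm{x-\hat K_i^{-1}b}\leq\delta\norm{b}$. Moreover,
\[
\norm{\hat K_i^{-1}-K[F_i,F_i]^{-1}}\leq2\kappa^2\cdot10n^2\delta=\tfrac15N^2\delta.
\]
This proves (b). For (c), use (b) with $F_i=F$ and $b=-\hat K[F,T]u$. Since $\norm{b}\leq2\norm{u}$, the error is at most $(2N^2+10n^2\kappa)\delta\norm{u}$.
\end{proof}

\subsection{The two sweeps}\label{ss:sweeps}
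Compute the hierarchy of Lemma~\ref{l:tree} and set
\begin{equation}\label{e:tol}
\delta_\ell:=\varepsilon N^{-4D-8-3\ell},\qquad0\leq\ell\leq D.
\end{equation}
On the leaves, all operations below are carried out exactly. On any other piece of depth $\ell$, they use Lemma~\ref{l:solve} with $\delta=\delta_{\ell+1}$.

The first sweep runs from the leaves to the root. On each piece it performs two steps.
\begin{enumerate}
\item For every $z\in T$, compute $\Phi e_z$ and apply $\hat K[T,U]$ to it. By \eqref{e:up}, this approximates column $z$ of $S_P$. Pass the symmetric part of the resulting matrix to the parent.
\item For $i=1,\dots,|F|$, compute the last diagonal entry $q_{P,i}$ of $K[F_i,F_i]^{-1}$ by one solve.
\end{enumerate}
Cramer's rule gives $q_{P,i}=\det K[F_{i-1},F_{i-1}]/\det K[F_i,F_i]$. Hence, by \eqref{e:det},
\begin{equation}\label{e:prod}
\det A=\prod_P\prod_iq_{P,i}^{-1}.
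\end{equation}
We output this product with the computed values of $q_{P,i}$.

The second sweep runs from the root, where $T$ is empty, to the leaves. Given an approximation of $\Gamma[T,T]$, it evaluates \eqref{e:down} as follows. Apply $\Phi$ to each column, transpose the result, and apply $\Phi$ to each column again. Then add $K[F,F]^{-1}$, computed column by column. The result contains approximations of $\Gamma[T_{P_1},T_{P_1}]$ and $\Gamma[T_{P_2},T_{P_2}]$, which are passed to the children. Every edge lies in a leaf, so the leaves deliver all the entries in \eqref{e:goal}.

\section{Error Analysis}\label{s:err}
Each level amplifies errors by at most a fixed power of $N$. As there are only $O(\log n)$ levels, the tolerances \eqref{e:tol} absorb this loss.

\begin{theorem}[Determinant and selected entries of the inverse]\label{t:main}
Let $A$ be a planar network matrix satisfying \eqref{e:spec}, and let $0<\varepsilon\leq1/2$. The algorithm of Section~\ref{ss:sweeps} uses $O(n\log^C(n\kappa/\varepsilon))$ arithmetic operations, where $C$ is an absolute constant. With probability at least $1-1/n$, it returns numbers $\tilde\Delta$ and $\tilde\Gamma_{yz}$ with
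\[
|\tilde\Delta-\det A|\leq\varepsilon\det A,\qquad|\tilde\Gamma_{yz}-\Gamma_{yz}|\leq\varepsilon\quad\text{whenever }A_{yz}\neq0.
\]
\end{theorem}
\begin{proof}
All tolerances satisfy $\delta_\ell\leq N^{-3}$ and $\log(1/\delta_\ell)\lesssim1$. At most $3n(D+1)$ pieces have children. By a union bound, all setups in Lemma~\ref{l:solve} succeed with probability at least $1-1/n$. We assume that they do.

\emph{Coarse matrices.} We show by induction from the leaves that the approximation of $S_P$ at depth $\ell$ has entrywise error at most $\delta_\ell$. On leaves there is no error. Otherwise, Lemma~\ref{l:solve} applies with $\delta=\delta_{\ell+1}$. Since $\norm{\hat K}\leq2$ and $\norm{\Phi}\leq2\kappa$, each computed column has error at most
\[
2\cdot3N^2\delta+10n^2\delta\cdot2\kappa\leq7N^2\delta\leq N^3\delta=\delta_\ell.
\]
Taking the symmetric part preserves the entrywise bound.

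\emph{Determinant.} The product \eqref{e:prod} has $n$ factors. Each $q_{P,i}$ is at least one by Lemma~\ref{l:nest}, and it is computed with error at most $N^2\delta_0$. Thus
\[
|\log\tilde\Delta-\log\det A|\leq2nN^2\delta_0\leq\varepsilon/2,
\]
which implies the first estimate.

\emph{Inverse.} We show by induction from the root that the approximation of $\Gamma[T,T]$ at depth $\ell$ has entrywise error at most $\gamma:=N^{4\ell}\delta_0$. Note that $\delta\leq\gamma\leq N^{-8}$ and $\norm{\Gamma}\leq\kappa$. The given matrix therefore has error at most $n\gamma$ in norm, and its own norm is at most $2\kappa$. After the first application of $\Phi$, the error in norm is at most
\[
2\kappa\cdot n\gamma+\sqrt n\cdot3N^2\delta\cdot2\kappa\leq N^3\gamma,
\]
and the computed matrix has norm at most $3\kappa^2$. After the second application and the addition of $K[F,F]^{-1}$, the error is at most
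\[
2\kappa N^3\gamma+\sqrt n\cdot3N^2\delta\cdot3\kappa^2+\sqrt n\,N^2\delta\leq N^4\gamma.
\]
This completes the induction. On the leaves, the final error is at most $N^{4D+4}\delta_0\leq\varepsilon$.

\emph{Cost.} A piece with children requires one setup and $O(|U|)$ of the tasks in Lemma~\ref{l:solve}. Its cost is thus $\lesssim1+|U|^2$, where $|U|\leq|T_{P_1}|+|T_{P_2}|$. A leaf costs $O(1)$. Summing with \eqref{e:sumsq} gives \eqref{e:cost}.
\end{proof}

\section{Practical Aspects}\label{s:prac}
We close with two applications and with the limits of the result.

\subsection{Spanning trees and effective resistances}
The weight of a spanning tree is the product of the weights of its edges.

\begin{corollary}[Counting spanning trees]
Let a connected simple planar graph have $n\geq3$ vertices and edge weights in $[1,W]$. With high probability, the total weight of its spanning trees and the effective resistances of all its edges can be computed to relative accuracy $\varepsilon$ in $O(n\log^C(nW/\varepsilon))$ arithmetic operations.
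\end{corollary}
\begin{proof}
Let $L$ be the weighted Laplacian with the row and column of one vertex deleted. By Kirchhoff's theorem, $\det L$ is the total weight of the spanning trees. We have $L\leq2nW\,I$. Applying the Cauchy--Schwarz inequality along a path to the deleted vertex gives $L\geq n^{-2}I$. Thus $A:=L/(2nW)$ is a planar network matrix with $\kappa=2n^3W$.

The resistance of the edge $\{y,z\}$ is $(\Gamma_{yy}+\Gamma_{zz}-2\Gamma_{yz})/(2nW)$, where entries at the deleted vertex are zero. It is at least $1/(nW)$. Theorem~\ref{t:main} with accuracy $\varepsilon/2$ proves the claim.
\end{proof}

\subsection{High contrast}
Consider linear finite elements for $-\operatorname{div}(c\nabla u)$ with a positive scalar coefficient $c$ and Dirichlet conditions, on a plane triangulation without obtuse angles. Up to scaling, the stiffness matrix is a planar network matrix. The contrast of $c$ enters \eqref{e:cost} only through $\log\kappa$, regardless of the number and shape of the channels or inclusions.

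\subsection{Limitations}
The bound \eqref{e:cost} counts arithmetic operations and comparisons on real numbers; we have not analysed rounding errors. The exponent $C$ has not been optimized, and the method has not been tested numerically. The result is an approximation, so it does not improve the cost of computing all digits of the number of spanning trees. Finally, the sign conditions on $A$ are used both for total nonnegativity and for the preconditioner. Indefinite planar matrices and general Kasteleyn matrices are not covered.

\end{document}
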